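\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\EM}{\mathrm{EM}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\score}{\mathrm{score}}

\title{Lower Bounds for Embedding into Distributions over Retractions:\\
A Nearly Tight Gap for 0-Extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fakcharoenphol, Harrelson, Rao and Talwar~\cite{FHRT03} proved that a finite
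metric can be mapped at random onto any $k$ of its points, keeping those points
fixed, with expected stretch $O(\log k/\log\log k)$. This is the best known
approximation ratio for the 0-extension problem. The known lower bounds fall
short by a power of $\log k$. They are $\Omega(\log^{2/3}k)$ for the expected
stretch, and $\Omega(\sqrt{\log k})$ for the integrality gap of the stronger
earthmover relaxation.

We show that both quantities are $\Omega(\log k/(\log\log k)^3)$. It follows
that, under the Unique Games Conjecture, 0-extension is NP-hard to approximate
within a factor of this order. The integrality gaps, and conditionally the
approximability of the problem, are thus determined up to a factor
$O((\log\log k)^2)$.

We also obtain the same lower bound for flow sparsifiers that are distributions
over contractions, and for embeddings into distributions over any family of
metrics on which the earthmover relaxation has a constant gap.
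\end{abstract}

\section{Introduction}

A standard way to approximate a problem on a metric is to replace the metric by
a random simpler one. Bartal~\cite{Bartal96} developed this method with trees as
the targets, and Fakcharoenphol, Rao and Talwar~\cite{FRT03} reduced the expected
distortion on $n$ points to the optimal $O(\log n)$. Carroll and
Goel~\cite{CG04} asked whether richer targets could remove the logarithm. They
proved that no family of graphs with an excluded minor can do so.

There is another way to try to remove it. In many applications the structure of
the target is only a means to an end. What the algorithm needs is to move every
point to one of $k$ given \emph{terminals}, keeping the terminals fixed and
stretching distances little. Such a map is called a \emph{retraction}. Its
target is the terminal metric itself, which may be arbitrarily complicated, so
lower bounds for trees or for excluded minors do not apply.

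Finding the cheapest retraction is the \emph{0-extension} problem of
Karzanov~\cite{Karzanov98}, a generalization of multiway cut. C\u{a}linescu,
Karloff and Rabani~\cite{CKR04} rounded its \emph{metric relaxation} by
constructing a distribution over retractions with expected stretch $O(\log k)$.
Fakcharoenphol, Harrelson, Rao and Talwar~\cite{FHRT03} improved this to
$O(\log k/\log\log k)$, so here the bound for trees can indeed be beaten. By how
much has remained open. The same quantity appears in the best general upper
bounds for Lipschitz extension~\cite{LN05} and for vertex flow
sparsifiers~\cite{LM10,CLLM10,EGKRTT14,MM16}.

On the other side, C\u{a}linescu \emph{et al.}~\cite{CKR04} used expanders to
show that the metric relaxation has gap $\Omega(\sqrt{\log k})$. Twenty years
later, Schwartz and Tur~\cite{ST21} raised this to $\Omega(\log^{2/3}k)$ with a
randomly twisted product of two expanders. The \emph{earthmover relaxation} of
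Chekuri \emph{et al.}~\cite{CKNZ04} is stronger, and Karloff \emph{et
al.}~\cite{KKMR09} proved that its gap is $\Omega(\sqrt{\log k})$. This second
gap is the one that matters for complexity: Manokaran \emph{et
al.}~\cite{MNRS08} showed that, under the Unique Games Conjecture~\cite{Khot02},
no polynomial time algorithm improves on it. To our knowledge these are the best
previous lower bounds on the two gaps.

We show that the earthmover relaxation has integrality gap
\[
  \Omega\!\left(\frac{\log k}{(\log\log k)^3}\right).
\]
The same bound follows for the metric relaxation and for the expected stretch of
distributions over retractions. In all three problems the correct exponent of
$\log k$ is therefore $1$, and under the Unique Games Conjecture the algorithm
of~\cite{FHRT03} is optimal up to a factor $O((\log\log k)^2)$.

We then give two further consequences. The first is a nearly tight lower bound
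for flow sparsifiers obtained by averaging contractions. The second returns to
the question of Carroll and Goel. If the earthmover relaxation has a constant
gap on a family of targets, then distributions over that family need distortion
$(\log k)^{1-o(1)}$, whether or not the family excludes a minor.

Note that our bounds do not match the upper bound exactly. A factor of
$(\log\log k)^2$ remains.

\subsection{Techniques}

The terminals form a tower with about $\log\log k$ levels, and edge lengths
double from each level to the next. Level $j$ has two coordinates. The first,
$p_j$, is a vertex of a random graph. The second, $a_j$, is an element of a
cyclic group. Crossing an edge of level $j$ adds a random amount to $a_{j-1}$. A
fractional solution can spread itself uniformly over the lowest coordinate
$a_0$, and then it follows every edge at no loss. A retraction has to choose a
value of $a_0$. We show that it then cannot follow the edges of level $1$
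cheaply, so it must nearly ignore that level. In particular it ignores $a_1$, so
it cannot follow level $2$, and so on. In the end it sends most points close to
one terminal, which is too expensive.

Two ingredients come from earlier work. The use of a randomly twisted product
for this problem is due to Schwartz and Tur~\cite{ST21}, and repeating their
product is the natural way to try to raise the exponent. Fractional solutions
that are uniform on the orbits of a group of isometries are in the spirit of
Karloff \emph{et al.}~\cite{KKMR09}. The obstacle to repeating the product is
that arbitrary random twists create shortcuts through the lower levels. We twist
only by translations, which commute with all the edges. The coordinate $p_j$
supplies the randomness and the coordinate $a_j$ supplies the symmetry.

The main lemma says that, for every map from the vertices of one of the random
graphs into the tower, edges are hardly more likely than random pairs to have
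nearby images. Statements of this kind are nonlinear spectral gap inequalities;
see~\cite{MN15,ADTT25}. For a target independent of the graph, and at our
degrees, a union bound would prove it. Our target contains the graph itself, and
without the twists the statement would be false. We remove the dependence by
revealing a small random set of edges last. Finally, we apply the lemma in such
a way that the errors of different levels add rather than multiply.

\section{Definitions and Preliminaries}

\begin{definition}
An instance of \emph{0-extension} consists of a finite metric space $(T,\rho)$
of terminals, a finite set $V\supseteq T$, and a weight $c(u,v)\ge0$ for each
unordered pair from $V$. A \emph{retraction} is a map $f:V\to T$ that fixes
every terminal. Its cost is
\[
  \cost(f)=\sum_{\{u,v\}}c(u,v)\,\rho(f(u),f(v)),
\]
and $\OPT$ is the least cost of a retraction.
\end{definition}

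For probability distributions $\mu,\mu'$ on $T$, the \emph{earthmover distance}
$\EMD(\mu,\mu')$ is the minimum of $\E\,\rho(x,x')$ over all couplings $(x,x')$
of $\mu$ and $\mu'$. It is a metric, and it agrees with $\rho$ on point masses.

\begin{definition}
A \emph{fractional solution} assigns a distribution $\mu_v$ on $T$ to each
$v\in V$, with the point mass at $t$ assigned to each terminal $t$. Its cost is
$\sum c(u,v)\,\EMD(\mu_u,\mu_v)$. The least such cost, $\EM$, is the value of
the \emph{earthmover relaxation}. The \emph{metric relaxation} minimizes
$\sum c(u,v)\,\delta(u,v)$ over all semimetrics $\delta$ on $V$ that extend
$\rho$. The \emph{gap} of a relaxation is the ratio of $\OPT$ to its value.
\end{definition}

\begin{definition}
Let $\delta$ be a metric on $V$. A distribution over retractions $f:V\to T$ has
\emph{expected stretch} at most $\alpha$ if
$\E\,\delta(f(u),f(v))\le\alpha\,\delta(u,v)$ for all $u,v\in V$.
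\end{definition}

We use Hoeffding's inequality in the following form.

\begin{proposition}\label{prop:hoeffding}
If $s$ independent events each have probability at most $\beta$, then the
probability that more than $(\beta+\eps)s$ of them occur is at most
$\exp(-2\eps^2s)$.
\end{proposition}

Multigraphs may have loops, and a loop adds two to the degree of its vertex.
Every edge, including a loop, can be traversed in two directions. A walk is
\emph{reduced} if it never traverses an edge and then immediately traverses the
same edge in the opposite direction. If all degrees are at most $D$, then at
most $(D+1)^g$ walks of at most $g$ steps start at any given vertex. We write
$\Z_N$ for the integers modulo $N$.

\section{Distributions over Retractions}

\subsection{Outline}

We first define a random metric on the terminals. Lemma~\ref{lem:mix} is the
mixing property of its edges. Lemma~\ref{lem:level} uses it to show that if a
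cheap map can be predicted without looking at the levels below $j$, then it can
be predicted almost as well without looking at level $j$ either.
Theorem~\ref{thm:main} applies this to all the levels in turn. The routine
estimates for the random graphs are left to Lemma~\ref{lem:tame} at the end of
the section.

\subsection{Results}

Let $N$ be a sufficiently large prime, and put
\[
 h=\lceil\log_2N\rceil,\quad m=\lceil\log_2h\rceil,\quad \eps=\frac1h,\quad
 d=h^7,\quad M=dN,\quad \Delta=8d,\quad
 g=\left\lfloor\frac{\ln N}{4\ln(2\Delta)}\right\rfloor .
\]
Then $g=\Theta(\log N/\log\log N)$, and
\begin{equation}\label{eq:param}
 (2\Delta)^g\le N^{1/4},\qquad g\le h\le 2^m .
\end{equation}

\paragraph{The terminals.}
Let $T=\Z_N^{2m+1}$. We name the coordinates
\[
  a_0,\ p_1,a_1,\ p_2,a_2,\ \ldots,\ p_m,a_m ,
\]
and call the subscript of a coordinate its \emph{level}. For $1\le j\le m+1$, a
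\emph{$j$-cell} is a set obtained by fixing all coordinates of level at least
$j$. Thus a $1$-cell consists of $N$ terminals that differ only in $a_0$, and
the only $(m+1)$-cell is $T$.

\paragraph{The edges.}
For each $1\le j\le m$ and $\theta\in\{0,1\}$, take a set $E_{j,\theta}$ of $M$
\emph{labels}, called a \emph{class}. Give every label $e$ a uniformly random
triple $(u_e,v_e,w_e)\in\Z_N^3$, independently. Let $G_j$ be the multigraph on
$\Z_N$ with an edge from $u_e$ to $v_e$ for each $e\in E_{j,0}\cup E_{j,1}$. For
$e\in E_{j,\theta}$, let $z_e\in T$ be the vector with
\[
  p_j(z_e)=v_e-u_e,\qquad a_j(z_e)=\theta\,(v_e-u_e),\qquad a_{j-1}(z_e)=w_e,
\]
and with all other coordinates zero.

A \emph{path} in $T$ is a sequence of steps of the following kinds.
\begin{enumerate}
\item A step of level $0$ adds any amount to $a_0$. It has length $g$.
\item A step of level $j\ge1$ uses a label $e\in E_{j,0}\cup E_{j,1}$. It either
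  goes forward, from a terminal $x$ with $p_j(x)=u_e$ to $x+z_e$, or backward,
  from a terminal $x$ with $p_j(x)=v_e$ to $x-z_e$. It has length $2^j$.
\end{enumerate}
Let $\rho(x,x')$ be the length of a shortest path from $x$ to $x'$, truncated at
$2^mg$. This is a metric on $T$.

The steps of level $j\ge1$ in a path trace a walk $W_j$ in $G_j$. Suppose that
$W_j$ traverses an edge and immediately returns along it. Then we can delete
those two steps from the path. Indeed, their vectors cancel, and whether a step
of another level is allowed does not depend on the coordinates they change. So
we may always assume that $W_j$ is reduced.

\paragraph{The radii.}
Put
\[
 \tau_j=2^{j-3}g,\qquad t_j=\frac{(2^j-1)g}{2},\qquad
 t_{j,\theta}=t_{j-1}+(\theta+1)\tau_j .
\]
Then $t_0=0$ and $t_{j,0}<t_{j,1}=t_j<2^{j-1}g$. Consequently, a path of length
at most $t_j$ has fewer than $g$ steps of level $j$. If $j\ge2$, it also has
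fewer than $g$ steps of level $j-1$. If $j=1$, it has no step of level $0$.

Call a vertex of a multigraph \emph{exposed} if a nonempty reduced closed walk
of at most $g$ steps starts there. Call a multigraph on $\Z_N$ \emph{tame} if
its degrees are at most $\Delta$ and at most $\eps N$ of its vertices are
exposed. Deleting edges preserves tameness. By Lemma~\ref{lem:tame} below, the
following hold with probability $1-o(1)$:
\begin{itemize}
\item[(P1)] Every $G_j$ is tame.
\item[(P2)] For every class and every $u\in\Z_N$, at least $(1-\eps)d$ labels
  $e$ of the class have $u_e=u$.
\end{itemize}
The third property that we need is the main technical step.

\begin{lemma}\label{lem:mix}
With probability $1-o(1)$, the following holds as well:
\begin{itemize}
\item[\textup{(P3)}] For every class $E_{j,\theta}$ and all maps
  $y,y':\Z_N\to T$,
  \[
   \Pr_{e\in E_{j,\theta}}\bigl[\rho(y(u_e),y'(v_e))\le t_{j,\theta}\bigr]
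   \ \le\
   \Pr_{u,v\in\Z_N}\bigl[\rho(y(u),y'(v))\le t_{j,\theta}\bigr]+6\eps ,
  \]
  where $e$ is uniform, and $u,v$ are uniform and independent.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a class $E_{j,\theta}$. Call a path \emph{short} if its length is at most
$t_{j,\theta}$. Since $t_{j,\theta}<2^mg$, two terminals are within distance
$t_{j,\theta}$ exactly when a short path joins them.

Let $s=h^5N$, and let $S\subseteq E_{j,\theta}$ be a set of $s$ labels. Given
$y$ and $y'$, let $\beta_S$ be the fraction of pairs $(u,v)\in\Z_N^2$ for which
some short path from $y(u)$ to $y'(v)$ uses no label of $S$. Say that a label
$e\in S$ is \emph{$S$-close} if some short path from $y(u_e)$ to $y'(v_e)$ uses
no label of $S\setminus\{e\}$.

\begin{claim}\label{claim:one}
Fix $S$, $y$ and $y'$. Condition on the triples of all labels outside $S$, and
suppose that $G_j-S$ and all the other graphs $G_i$ are tame. Then $\beta_S$ is
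determined, the events ``$e$ is $S$-close'' for $e\in S$ are independent, and
each has probability at most $\beta_S+3\eps$.
\end{claim}

\begin{proof}
The number $\beta_S$ does not involve the triples of $S$. After the
conditioning, the event for $e$ depends only on $(u_e,v_e,w_e)$, which gives
independence. Suppose that $e$ is $S$-close, and take a witnessing path whose
walk $W_j$ is reduced. There are three cases.

\emph{The walk $W_j$ does not use $e$.} Then $(u_e,v_e)$ is one of the pairs
counted by $\beta_S$. This has probability $\beta_S$.

\emph{The walk $W_j$ uses $e$ in both directions.} Then two successive uses of
$e$ have opposite directions. Between them lies a closed walk that starts at
$u_e$ or $v_e$ and uses no label of $S$. It is reduced, it has at most $g$
steps, and it is nonempty because $W_j$ is reduced. So $u_e$ or $v_e$ is exposed
in $G_j-S$. This has probability at most $2\eps$.

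\emph{The walk $W_j$ uses $e$ exactly $\nu\ge1$ times, always in the same
direction.} Condition also on $u_e$ and $v_e$, so that only $w_e$ is random. The
endpoints of the path are now fixed. The walk $W_j$ starts at $p_j(y(u_e))$ and
lies in the multigraph $(G_j-S)+e$, whose degrees are at most $\Delta+2$. If
$j\ge2$, the walk $W_{j-1}$ starts at $p_{j-1}(y(u_e))$ and lies in $G_{j-1}$.
If $j=1$, there are no steps of level $j-1$, and we take $W_{j-1}$ to be empty.
Both walks have at most $g$ steps. By~\eqref{eq:param} there are at most
$(2\Delta)^{2g}\le\sqrt N$ candidates for the pair $(W_{j-1},W_j)$, and the set
of candidates does not depend on $w_e$.

Only steps of levels $j-1$ and $j$ change the coordinate $a_{j-1}$. Hence a
candidate can come from a witnessing path only if
\[
  a_{j-1}(y'(v_e))-a_{j-1}(y(u_e))=\pm\nu\,w_e+b \qquad\text{in }\Z_N ,
\]
where $\nu$, the sign and $b$ are determined by the candidate and do not depend
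on $w_e$. Since $1\le\nu\le g<N$ and $N$ is prime, exactly one value of $w_e$
satisfies this equation. So the third case has probability at most
$N^{-1/2}\le\eps$.
\end{proof}

Call $S$ \emph{good} if, for all $y$ and $y'$, at most $(\beta_S+4\eps)s$ of its
labels are $S$-close. There are $N^{2(2m+1)N}\le\exp(h^3N)$ pairs of maps
$y,y'$. Under the hypothesis of Claim~\ref{claim:one},
Proposition~\ref{prop:hoeffding} shows that each pair violates the bound with
probability at most $\exp(-2\eps^2s)=\exp(-2h^3N)$. That hypothesis holds
whenever (P1) does. Therefore, for each fixed $S$,
\[
  \Pr[\text{(P1) holds and $S$ is not good}]\le\exp(-h^3N).
\]
Now average over $S$, apply Markov's inequality, and take a union bound over the
$2m$ classes. With probability $1-o(1)$, in every class all but an $\eps$
fraction of the $s$-element sets are good. We show that this implies (P3).

Fix the triples, a class, and maps $y,y'$. Write $\gamma$ and $\beta$ for the
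probabilities on the left and on the right in (P3). For each label $e$ counted
by $\gamma$, choose a short path $P_e$ from $y(u_e)$ to $y'(v_e)$. It uses at
most $g$ labels of the class.

Choose a uniformly random $s$-element subset $S$ of the class, and then a
uniformly random $e\in S$. The label $e$ is uniform in the class. Given $e$,
each other label of the class belongs to $S$ with probability at most $s/M$. So
if $e$ is counted by $\gamma$, the path $P_e$ uses a label of $S\setminus\{e\}$
with probability at most $gs/M\le\eps$. It follows that
\[
  \Pr[e\text{ is $S$-close}]\ge\gamma-\eps .
\]
On the other hand, $\beta_S\le\beta$ for every $S$, and $S$ is good with
probability at least $1-\eps$. Hence
\[
  \Pr[e\text{ is $S$-close}]\le\beta+5\eps .
\]
Together these give $\gamma\le\beta+6\eps$.
\end{proof}

From now on, fix triples for which (P1), (P2) and (P3) hold. A \emph{random
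step} of the class $E_{j,\theta}$ is a pair $(e,x)$, where $e$ is uniform in the
class and $x$ is uniform among the terminals with $p_j(x)=u_e$. Given a map
$f:T\to T$, let
\[
  \kappa_{j,\theta}=\Pr\bigl[\rho(f(x),f(x+z_e))>\tau_j\bigr]
\]
for a random step of that class. A \emph{guess} for $f$ is any map
$\lambda:T\to T$. Its \emph{score} at radius $t$ is
\[
  \score_t(\lambda)=\Pr_{x\in T}\bigl[\rho(f(x),\lambda(x))\le t\bigr].
\]

\begin{lemma}\label{lem:level}
Let $1\le j\le m$, and let $\lambda$ be a guess that is constant on every
$j$-cell. Then there is a guess $\lambda'$, constant on every $(j+1)$-cell, with
\[
  \score_{t_j}(\lambda')\ \ge\ \score_{t_{j-1}}(\lambda)
   -\kappa_{j,0}-\kappa_{j,1}-14\eps .
\]
\end{lemma}

\begin{proof}
A \emph{$\theta$-line} is a set obtained by fixing all coordinates of level
greater than $j$, together with the value of $a_j-\theta p_j$. The
$\theta$-lines partition $T$ into sets of equal size. Each of them is a union of
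$N$ $j$-cells $C_u$, indexed by the value $u$ of $p_j$. For $e\in E_{j,\theta}$,
adding $z_e$ preserves $a_j-\theta p_j$ and all higher coordinates. So it maps
the cell $C_{u_e}$ of a $\theta$-line bijectively onto the cell $C_{v_e}$ of the
same line.

Let $\psi$ be any guess that is constant on $j$-cells. For $u\in\Z_N$, let
$\psi^{\theta,u}(x)$ be the value of $\psi$ on the cell $C_u$ of the
$\theta$-line through $x$. Put $t=t_{j,\theta}$. We first show that
\begin{equation}\label{eq:spread}
 \frac1N\sum_{u\in\Z_N}\score_t(\psi^{\theta,u})\ \ge\
 \score_{t-\tau_j}(\psi)-\kappa_{j,\theta}-7\eps .
\end{equation}

Fix a $\theta$-line $L$. Let $y(u)$ be the value of $\psi$ on $C_u$. For each
$v$, choose a uniformly random $x_v\in C_v$ and put $y'(v)=f(x_v)$. Property
(P3) holds for every outcome of these choices, so we may take expectations in
it. A uniform point of $C_{v_e}$ can be written as $x+z_e$ with $x$ uniform in
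$C_{u_e}$, and then $y(u_e)=\psi(x)$. Thus
\begin{align*}
 \Pr_{u\in\Z_N,\ x\in L}\bigl[\rho(y(u),f(x))\le t\bigr]+6\eps
 \ &\ge\ \Pr_{e,\ x\in C_{u_e}}\bigl[\rho(\psi(x),f(x+z_e))\le t\bigr]\\
 &\ge\ \Pr_{e,\ x\in C_{u_e}}\bigl[\rho(\psi(x),f(x))\le t-\tau_j\bigr]\\
 &\qquad-\Pr_{e,\ x\in C_{u_e}}\bigl[\rho(f(x),f(x+z_e))>\tau_j\bigr],
\end{align*}
where the second step is the triangle inequality. By (P2), the first probability
in the last expression is at least
\[
  \Pr_{x\in L}\bigl[\rho(\psi(x),f(x))\le t-\tau_j\bigr]-\eps .
\]
Now average over the lines $L$. The pair $(e,x)$ becomes a random step of
$E_{j,\theta}$, and we obtain~\eqref{eq:spread}.

Apply~\eqref{eq:spread} with $\theta=0$ and $\psi=\lambda$, and let $\lambda_1$
be the guess $\lambda^{0,u}$ with the highest score at radius $t_{j,0}$. Since
$t_{j,0}-\tau_j=t_{j-1}$,
\[
 \score_{t_{j,0}}(\lambda_1)\ge\score_{t_{j-1}}(\lambda)-\kappa_{j,0}-7\eps .
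\]
The guess $\lambda_1$ is constant on $0$-lines. So we can write
$\lambda_1(x)=\Lambda(a_j(x),x_{>j})$, where $x_{>j}$ lists the coordinates of
level greater than $j$.

Next apply~\eqref{eq:spread} with $\theta=1$ and $\psi=\lambda_1$. Here
$t=t_j$ and $t-\tau_j=t_{j,0}$, and
\[
  \lambda_1^{1,u}(x)=\Lambda\bigl(a_j(x)-p_j(x)+u,\ x_{>j}\bigr).
\]
For each $x$, the first argument runs through $\Z_N$ as $u$ does. The left side
of~\eqref{eq:spread} is therefore the average, over $a\in\Z_N$, of the scores of
the guesses $x\mapsto\Lambda(a,x_{>j})$. Each of these is constant on
$(j+1)$-cells. Let $\lambda'$ be the one with the highest score.
\end{proof}

We are ready for the lower bound itself.

\begin{theorem}\label{thm:main}
For every sufficiently large $k$ there is an instance of 0-extension with at
most $k$ terminals, and at most $2k$ vertices in all, such that
\[
  \EM\le2\qquad\text{and}\qquad
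  \OPT=\Omega\!\left(\frac{\log k}{(\log\log k)^3}\right).
\]
\end{theorem}

\begin{proof}
Use the terminal metric $(T,\rho)$ above. Add one non-terminal for each
$1$-cell, and write $[x]$ for the non-terminal of the $1$-cell containing $x$.
Give each pair $\{x,[x]\}$ weight $1/(g|T|)$. For each class $E_{j,\theta}$ and
each possible value $(e,x)$ of a random step of that class, add $2^{-j}/(2m)$
times its probability to the weight of the pair $\{[x],[x+z_e]\}$. We ignore
pairs whose two members coincide.

A retraction is the same thing as a map $f:T\to T$ that is constant on
$1$-cells, where $f(x)$ is the image of $[x]$. Its cost is
\begin{equation}\label{eq:cost}
 \frac{\E_{x\in T}\,\rho(x,f(x))}{g}
 \ +\ \frac1{2m}\sum_{j,\theta}\frac{\E\,\rho(f(x),f(x+z_e))}{2^j},
\end{equation}
where the expectation in the term $(j,\theta)$ is over a random step of
$E_{j,\theta}$.

\emph{The fractional solution.} Assign to $[x]$ the uniform distribution on the
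$1$-cell of $x$. Any two terminals in a $1$-cell are within distance $g$, so
$\EMD(\mu_x,\mu_{[x]})\le g$. If $(e,x)$ is a step of level $j$, then adding
$z_e$ maps the $1$-cell of $x$ bijectively onto the $1$-cell of $x+z_e$, and it
moves each point by at most $2^j$. So $\EMD(\mu_{[x]},\mu_{[x+z_e]})\le2^j$.
Each of the two groups of weights contributes at most $1$, and $\EM\le2$.

\emph{The retractions.} Suppose that some $f$ has cost at most
$\alpha=g/(64m)$. Since $\tau_j=2^jg/8$, Markov's inequality
and~\eqref{eq:cost} give
\[
  \sum_{j,\theta}\kappa_{j,\theta}\le\frac8g\cdot2m\alpha=\frac14 .
\]
The map $f$ is a guess for itself. It is constant on $1$-cells, and it has score
$1$ at radius $t_0=0$. Apply Lemma~\ref{lem:level} for $j=1,\ldots,m$ in turn.
The last guess is constant, so there is a terminal $x^*$ with
\[
  \Pr_{x\in T}\bigl[\rho(f(x),x^*)\le t_m\bigr]
  \ \ge\ 1-\frac14-14m\eps\ \ge\ \frac23 .
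\]
By~\eqref{eq:cost} and Markov's inequality, $\rho(x,f(x))\le4\alpha g$ for at
least three quarters of the terminals $x$. We have $4\alpha g\le2^{m-1}g$
by~\eqref{eq:param}, and $t_m<2^{m-1}g$. Hence more than a third of all
terminals satisfy $\rho(x,x^*)<2^mg$.

Each such $x$ is joined to $x^*$ by a path with fewer than $g$ steps of level
$m$. So $p_m(x)$ is within $g$ steps of $p_m(x^*)$ in $G_m$. By (P1)
and~\eqref{eq:param}, this leaves at most $N^{1/4}$ of the $N$ values of
$p_m(x)$. That is a contradiction for large $N$, and so $\OPT>g/(64m)$.

\emph{The size.} We have $\log|T|=\Theta(m\log N)$ and
$m=\Theta(\log\log N)=\Theta(\log\log|T|)$. Therefore
\[
  \frac gm=\Theta\!\left(\frac{\log N}{(\log\log N)^2}\right)
          =\Theta\!\left(\frac{\log|T|}{(\log\log|T|)^3}\right).
\]
Given $k$, let $N$ be the largest prime for which $|T|=N^{2m+1}\le k$. The next
prime is less than $2N$, so $\log|T|\ge\frac12\log k$ when $k$ is large. There
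are $|T|/N$ non-terminals.
\end{proof}

\begin{corollary}\label{cor:stretch}
The earthmover relaxation and the metric relaxation both have gap
$\Omega(\log k/(\log\log k)^3)$. Moreover, there is a metric on at most $2k$
points, with at most $k$ terminals, for which every distribution over
retractions has expected stretch $\Omega(\log k/(\log\log k)^3)$.
\end{corollary}

\begin{proof}
Take the fractional solution above, and put $\delta(u,v)=\EMD(\mu_u,\mu_v)$.
This is a metric on $V$ that extends $\rho$, and $\sum c(u,v)\delta(u,v)\le2$.
So both relaxations have value at most $2$. A distribution over retractions with
expected stretch $\alpha$ for $\delta$ has expected cost at most $2\alpha$, and
hence $2\alpha\ge\OPT$.
\end{proof}

\begin{lemma}\label{lem:tame}
Properties \textup{(P1)} and \textup{(P2)} hold with probability $1-o(1)$.
\end{lemma}

\begin{proof}
The degree of a vertex of $G_j$ is binomial with mean $4d$. By the Chernoff
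bound it exceeds $\Delta=8d$ with probability at most $\exp(-4d/3)$. The number
of labels in a class with $u_e=u$ is binomial with mean $d$. It is less than
$(1-\eps)d$ with probability at most $\exp(-\eps^2d/2)=\exp(-h^5/2)$. A union
bound over these $3mN$ events proves the degree bound and (P2).

Suppose that $u$ is exposed in $G_j$. Follow the reduced closed walk from $u$
until it first repeats a vertex. We obtain a simple path from $u$ with $i<g$
edges, followed by an edge that ends at one of the $i+1$ vertices of the path.
The last edge is not an edge of the path, because the walk is reduced.

There are at most $(4M)^{i+1}$ sequences of $i+1$ distinct labels of $G_j$ with
directions. Each has this form with probability at most
$N^{-(i+1)}\cdot(i+1)/N$. So $u$ is exposed with probability at most
\[
  \sum_{i<g}(4d)^{i+1}\,\frac{i+1}{N}\ \le\ g^2N^{-3/4}.
\]
By Markov's inequality, the probability that some $G_j$ has more than $\eps N$
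exposed vertices is at most $mhg^2N^{-3/4}=o(1)$.
\end{proof}

\section{Hardness, Sparsifiers and Other Targets}

\subsection{Outline}

The instance of Theorem~\ref{thm:main} is used three times. We first pass it
through a known reduction to obtain hardness of approximation. We then read its
weights as capacities, which gives the bound for flow sparsifiers. Finally, we
show that its terminal metric embeds poorly into every family on which the
earthmover relaxation can be rounded well.

\subsection{Results}

\begin{proposition}[Manokaran, Naor, Raghavendra and Schwartz~\cite{MNRS08}]
\label{prop:mnrs}
Assume the Unique Games Conjecture. If an instance of 0-extension has earthmover
gap greater than $\alpha$, then it is NP-hard to approximate 0-extension within
a factor $\alpha$ on instances with the same terminal metric.
\end{proposition}

Together with Theorem~\ref{thm:main}, this gives the following.

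\begin{theorem}\label{thm:hard}
Assume the Unique Games Conjecture. There is a constant $c_0>0$ such that, for
every sufficiently large $k$, it is NP-hard to approximate 0-extension with at
most $k$ terminals within a factor $c_0\log k/(\log\log k)^3$.
\end{theorem}

Now let $G$ be a graph with capacities $c$ and terminals $T$. A retraction $f$
defines a \emph{contraction} $G_f$ on the vertex set $T$. The capacity of
$\{x,x'\}$ in $G_f$ is the total capacity of the edges $\{u,v\}$ of $G$ with
$\{f(u),f(v)\}=\{x,x'\}$. A distribution over retractions defines a graph
$H=\E\,G_f$ by averaging these capacities. Every multicommodity demand between
terminals that can be routed in $G$ can also be routed in $H$. The
\emph{quality} of $H$ as a flow sparsifier is the least $q$ such that every
demand that can be routed in $H$ can be routed in $G$ with congestion $q$.
Quality $O(\log k/\log\log k)$ can always be achieved in this
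way~\cite{LM10,CLLM10,EGKRTT14}.

\begin{theorem}\label{thm:flow}
For every sufficiently large $k$ there is a capacitated graph with at most $k$
terminals for which every graph $H=\E\,G_f$ has quality
$\Omega(\log k/(\log\log k)^3)$.
\end{theorem}

\begin{proof}
Let $G$ be the graph of the instance in Theorem~\ref{thm:main}, with the weights
as capacities. Give its edges the lengths $\delta$ from the proof of
Corollary~\ref{cor:stretch}. Every path in $G$ between terminals $x$ and $x'$
has length at least $\rho(x,x')$.

Let $b(x,x')$ be the capacity of $\{x,x'\}$ in $H$. The demand $b$ can be routed
in $H$, so it can be routed in $G$ with congestion $q$. Comparing the total
length of this flow with the capacities gives
\[
  \OPT\le\E\,\cost(f)=\sum_{\{x,x'\}}b(x,x')\rho(x,x')
  \le q\sum_{\{u,v\}}c(u,v)\delta(u,v)\le2q . \qedhere
\]
\end{proof}

Finally, let $\mathcal F$ be a family of finite metrics. Say that $(T,\rho)$
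embeds into a distribution over $\mathcal F$ with distortion $D$ if there is a
random metric $\rho'\in\mathcal F$ on $T$ such that $\rho'\ge\rho$ always and
$\E\,\rho'\le D\rho$. Targets with Steiner points are covered by including their
submetrics in $\mathcal F$.

\begin{theorem}\label{thm:targets}
Suppose that every instance of 0-extension whose terminal metric lies in
$\mathcal F$ has earthmover gap at most $\Gamma$. Then, for every sufficiently
large $k$, some metric on at most $k$ points needs distortion
$\Omega\bigl(\log k/(\Gamma(\log\log k)^3)\bigr)$ in every embedding into a
distribution over $\mathcal F$.
\end{theorem}

\begin{proof}
Take the instance of Theorem~\ref{thm:main} and an embedding of its terminal
metric with distortion $D$. Keep the fractional solution, and keep couplings
that are optimal for $\rho$. Under $\rho'$ these couplings have expected total
cost at most $2D$. So for some $\rho'$, the same weights give an instance of
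earthmover value at most $2D$. That instance has a retraction of cost at most
$2\Gamma D$. Since $\rho\le\rho'$, we get $\OPT\le2\Gamma D$.
\end{proof}

The submetrics of graphs with a fixed excluded minor have $\Gamma=O(1)$
by~\cite{KPR93,AFHKTT04}. For them the sharper bound $\Omega(\log k)$ is already
known~\cite{CG04}. Theorem~\ref{thm:targets} assumes nothing about the targets
except that the relaxation can be rounded on them.

\section{Conclusions}

Carroll and Goel showed that the logarithm in probabilistic embeddings survives
when trees are replaced by graphs with an excluded minor. We have shown that, up
to powers of $\log\log k$, it also survives when the target is unrestricted and
the map only has to fix the terminals.

We do not know whether $O(\log k/\log\log k)$ is exactly tight. Our proof loses
one factor of $\log\log k$ because the random graphs have polylogarithmic
degree, and another because it adds the errors of all $m$ levels.

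A distribution over retractions with expected stretch $\alpha$ extends every
Lipschitz map from the terminals into a Banach space with loss $\alpha$, by
taking expectations. The optimal loss in that problem is known only to lie
between $\Omega(\sqrt{\log k})$ and $O(\log k/\log\log k)$; see~\cite{NR26}. Our
instance gives no lower bound for it, because the fractional solution is itself
a good extension. It does show that a bound of the form $(\log k)^{1-c}$, for
Lipschitz extension or for flow sparsifiers, cannot come from a distribution
over retractions with small expected stretch.

\end{document}
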